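\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\Ep{{\mathbf E}}
\newcommand\dd{{\mathrm d}}
\newcommand\cX{{\mathcal X}}
\newcommand\cP{{\mathcal P}}
\newcommand\cO{{\mathcal O}}
\newcommand\1{{\mathbf 1}}
\newcommand\jb[1]{\langle #1\rangle}

\title[Strong solutions at criticality]{Strong well-posedness of the scaling-critical
fractional KPZ equation at small coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fractional stochastic Burgers equation of index $3/2$ describes the equilibrium
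fluctuations of exclusion processes with long jumps at fixed asymmetry. It is invariant
under the $1{:}2{:}3$ scaling, hence out of reach of the pathwise theories of singular
SPDEs, and its solutions are known to be unique in law. We prove that, for all coupling
constants in a fixed neighbourhood of zero, stationary energy solutions are
probabilistically strong and pathwise unique. The solution map extends to a stochastic
flow of continuous, monotone and convex maps on a space of deterministic height functions.
The main step is a multiscale bound on the overlap of two copies of the associated polymer.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider an asymmetric exclusion process on $\Z$ in which a jump of length $z$ has rate
proportional to $|z|^{-1-\gamma}$. The exponent $\gamma=3/2$ is special, because diffusion
and asymmetry then balance at every scale without any tuning of the rates. Gon\c{c}alves
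and Jara \cite{GJ} showed that the limit points of the equilibrium fluctuations are energy
solutions of a fractional Stochastic Burgers Equation (SBE). This is the equation for the
slope $u=\partial_xh$ of
\begin{equation}\label{e:KPZ}
\partial_t h=\Lambda h+G\,(\partial_xh)^2+\sqrt2\,|\partial|^{-1/4}W ,
\end{equation}
where $\Lambda$ generates a $3/2$-stable process and $W$ is a space-time white noise.
Cannizzaro, Cardoso, Gr\"afner and Occelli \cite{CCGO} recently derived the same equation
for the normal modes of the ABC model with long jumps.

Equation \eqref{e:KPZ} is invariant under $h\mapsto r^{-1/2}h(r^{3/2}t,rx)$, with the same
value of $G$. The nonlinearity therefore does not become weaker at small scales, and, as
stressed in \cite{CCGO}, neither regularity structures \cite{Hai} nor paracontrolled
calculus \cite{GIP} apply. There is no Cole--Hopf transform either. What is known is
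uniqueness in law for the martingale problem. It was proved for $\gamma>3/2$ in
\cite{GP20}, at $\gamma=3/2$ in \cite{GPP}, and with a skew part in $\Lambda$ in
\cite{CCGO}. Pathwise uniqueness of energy solutions was obtained for $\gamma>5/2$ in
\cite{GuJ} and for $\gamma=2$ in \cite{GP18}.

These results leave open whether \eqref{e:KPZ} determines $h$ from $W$. At criticality this
is a real question, since randomness from arbitrarily small scales may survive in the
limit. For instance, the critical two-dimensional stochastic heat flow \cite{CSZ} is a
black noise \cite{GT}. To our knowledge, a strong solution of \eqref{e:KPZ} had not been
constructed for any $G\neq0$.

\medskip
\noindent\textbf{Main results and novelties.}
We show that there is $G_\star>0$ such that the following holds for $|G|\le G_\star$.
\begin{itemize}
\item Every stationary energy solution is a measurable function of its initial condition
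and its noise. In particular, pathwise uniqueness holds (Theorem \ref{t:strong}).
\item This function extends to a stochastic flow of continuous maps on a space of
deterministic heights, which contains flat and all bounded continuous data. The flow is
monotone, convex and a contraction for the uniform distance (Theorem \ref{t:flow}).
\item The limits found in \cite{CCGO} for $\gamma=3/2$ and a small fixed asymmetry are
strong solutions (Corollary \ref{c:ABC}).
\end{itemize}
The coupling is fixed: it does not tend to zero with a cutoff. We do not compute $G_\star$,
and we make no claim about larger couplings.

\medskip
\noindent\textbf{Strategy of the proof.}
We approximate \eqref{e:KPZ} by alternating the linear equation with the Brownian queue of
O'Connell and Yor \cite{OY}. This scheme preserves Brownian motion exactly, and it is
monotone and convex. Its derivative is therefore the law of a Markov chain in a random
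environment, which we call the polymer. By the Gaussian Poincar\'e inequality, the
influence of the noise at scale $r$ is at most $r^{-1/2}$ times the probability that two
copies of the polymer lie in the same interval of length $r$. We prove that this
probability is $O(r^{3/5})$, uniformly in the scheme. The approximations are then compact
in $L^2(\PP)$, and not only in law.

We never estimate the linearised equation, which is as singular as \eqref{e:KPZ}.
Convexity bounds the polymer kernel by a difference of two solutions, and each of them is
controlled by stationarity and the Cameron--Martin theorem. For small $G$, this bounds the
polymer kernel across one range of scales by the stable kernel plus a small error, with
high probability. By monotonicity, the good event can be chosen to depend only on the
noise in one time slab. Different scales use disjoint slabs, so bad scales are rare in the
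sense of large deviations.

Several general ideas are borrowed. Constructing strong solutions by compactness in Wiener
space goes back to \cite{DMN,MP}. The link between overlap and sensitivity to the noise is
a theme of \cite{Cha}. Iterating a comparison estimate across scales is the method of
\cite{Sil} for deterministic critical Hamilton--Jacobi equations. That strong existence and
joint uniqueness in law imply pathwise uniqueness is classical, see \cite{Kur}.

\medskip
\noindent\textbf{Organisation of the paper.}
Section \ref{s:model} contains the definitions, the main results and the scheme.
Section \ref{s:nonlin} estimates the nonlinear term in equilibrium, and Section \ref{s:det}
transfers these estimates to deterministic data. The overlap bound is proved in
Section \ref{s:overlap}, and the main theorems in Section \ref{s:limit}.
Appendix \ref{a:gauss} collects the Gaussian tools.

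\section{The critical equation}\label{s:model}

We write $\jb x=1+|x|$, and $|\partial|$ for the Fourier multiplier $|k|$. The norm of
$L^p(\PP)$ is $\|\cdot\|_p$; it is also used for random elements of a Hilbert space.
Brownian motions are two-sided and standard. The constants $C,c>0$ may change from line to
line, also when they appear as exponents.

Fix $\beta\in[-1,1]$ and let $\Lambda$ have symbol
$-|k|^{3/2}(1+i\beta\operatorname{sign}k)$. Then $e^{s\Lambda}$ is the convolution with a
stable probability density, which is at most $C\jb x^{-5/2}$ for $s\in[1/2,8]$. No
constant below depends on $\beta$. We put $\eta=\sqrt2|\partial|^{-1/4}W$.

\subsection{Martingale problem}
For a white noise $u$ and a bounded probability density $\kappa$ on $\R^2$, define the
element of the second chaos
\[
Q^\kappa(\varphi)=\int\varphi(x)\,{:}u\otimes u{:}\big(\kappa(\cdot-x,\cdot-x)\big)\,\dd x .
\]
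We write $Q^\delta$ when $\kappa$ is uniform on $[-\delta,0]\times[0,\delta]$, and
$Q^\delta_s$ for its value at $u_s$.

\begin{definition}\label{d:energy}
A continuous $\mathcal S'(\R)$-valued process $(u_t)_{0\le t\le T}$ is a stationary energy
solution with coupling $G$ if each $u_t$ is a standard white noise and the following hold
for $H\in\mathcal S(\R)$.
\begin{enumerate}
\item There are $C,\vartheta>0$ such that, for $0<\delta'<\delta<1/2$,
\[
\E\Big[\Big(\int_s^t(Q_r^\delta-Q_r^{\delta'})(H')\,\dd r\Big)^2\Big]
\le C\delta^\vartheta(t-s)\|H'\|_{L^2}^2 .
\]
\item The process
\[
M_t(H)=u_t(H)-u_0(H)-\int_0^tu_s(\Lambda^*H)\,\dd s
+G\lim_{\delta\to0}\int_0^tQ_s^\delta(H')\,\dd s
\]
is a continuous martingale in the filtration of $u$, with quadratic variation
$2t\||\partial|^{3/4}H\|_{L^2}^2$.
\item The process $(u_{T-t})_t$ satisfies (2) with $(-G,\Lambda^*)$ in place of
$(G,\Lambda)$.
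\end{enumerate}
\end{definition}

We use the following result of \cite{GPP}; see \cite[Appendix E]{CCGO} for $\beta\ne0$.

\begin{prop}\label{p:law}
Two stationary energy solutions with the same $G$ and $\beta$ have the same law.
\end{prop}

The \emph{noise} of $u$ is the space-time white noise $W$ determined by
$M_t(H)=-\eta(\1_{[0,t]}\otimes H')$. It is a measurable function of $u$, so the joint law
of $(u,W)$ is unique as well. The \emph{height} of $u$ starts from the primitive $B$ of
$u_0$ with $B(0)=0$, and is defined by
\begin{equation}\label{e:height}
h_t(\varphi)=B(\varphi)+\int_0^th_s(\Lambda^*\varphi)\,\dd s
+G\lim_{\delta\to0}\int_0^tQ_s^\delta(\varphi)\,\dd s+\eta(\1_{[0,t]}\otimes\varphi).
\end{equation}
Here $h_s(\Lambda^*\varphi)$ depends only on $u_s$, because $\Lambda^*\varphi$ has integral
zero. The existence of the limit for all $\varphi\in\mathcal S(\R)$ will follow from
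\eqref{e:EE}.

\subsection{Main results}

\begin{thm}\label{t:strong}
There exists $G_\star>0$ with the following property. For $|G|\le G_\star$,
$\beta\in[-1,1]$ and $T>0$, there is a measurable map $\mathcal F$ such that every
stationary energy solution $u$ on $[0,T]$, with noise $W$, satisfies
\[
u=\mathcal F(u_0,W)\quad\text{almost surely.}
\]
Moreover, $u_t$ is measurable with respect to $u_0$ and the restriction of $W$ to
$[0,t]\times\R$. In particular, two stationary energy solutions with the same initial
condition and the same noise coincide.
\end{thm}

To describe deterministic initial conditions, let
\[
\omega(x)=\jb x^{1/2}\log^2(e+|x|),\qquad
[f]_\delta=|f(0)|+\sup_{x,y}\frac{|f(x)-f(y)|}{\omega(x-y)\jb y^{\delta}} .
\]
Let $\cX$ be the Fr\'echet space of continuous functions $f=o(\omega)$ with
$[f]_\delta<\infty$ for all $\delta>0$. Freezing $f$ outside a large interval and
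mollifying shows that functions with derivative in $C_c^\infty$ are dense in $\cX$. Thus
$\cX$ is separable. Brownian motion belongs to $\cX$ by Lemma \ref{l:haar} and the law of
the iterated logarithm. Its support is $\{f\in\cX: f(0)=0\}$, the closure of its
Cameron--Martin space.

\begin{thm}\label{t:flow}
Let $|G|\le G_\star$. For every $s<t$ there is a random continuous map
$\Theta_{s,t}:\cX\to\cX$, measurable with respect to the restriction of $W$ to
$[s,t]\times\R$, such that:
\begin{enumerate}
\item $\Theta_{s,t}$ commutes with the addition of constants. If $B$ is a Brownian motion
independent of $W$, then $\Theta_{s,t}B$ is the height at time $t$ of the solution started
from $B$ at time $s$.
\item Almost surely, $f\mapsto\Theta_{s,t}f(x)$ is nondecreasing and convex for all $x$,
and $\|\Theta_{s,t}f-\Theta_{s,t}g\|_\infty\le\|f-g\|_\infty$ for all $f,g$.
\item For $r<s<t$, almost surely $\Theta_{r,t}=\Theta_{s,t}\circ\Theta_{r,s}$.
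\end{enumerate}
Property (1) determines $\Theta_{s,t}$ up to a null set.
\end{thm}

\begin{cor}\label{c:ABC}
Consider the ABC model of \cite{CCGO} with $\gamma=3/2$ and asymmetry $K_n\to K>0$, under
the assumptions of the second main theorem of that paper. If $K$ is small enough, each
limiting normal mode $\mathcal Z^\pm$ is a measurable function of $\mathcal Z^\pm_0$ and of
its driving noise $\mathcal W^\pm$.
\end{cor}

Indeed, after multiplying time and the field by constants, $\mathcal Z^\pm$ satisfies
Definition \ref{d:energy} with $G$ and $\beta$ proportional to $K$.

From now on we take $T=1$, by scaling. We also take $0<G\le1$, since $G=0$ is the linear
equation and $h\mapsto-h$ changes the sign of $G$.

\subsection{A monotone approximation}
Let $\varepsilon>0$ and let $B_0,B_1,\dots$ be Brownian motions, independent of each other
and of $W$. For a continuous function $f=O(\jb x^{3/4})$, put $w=f-B_k$ and
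\[
q(x)=\log\int_0^\infty
\exp\big\{\varepsilon^{-1/2}\big(w(x-\varepsilon y)-w(x)\big)-y\big\}\,\dd y .
\]
Let $\pi_x$ be the probability measure on $(0,\infty)$ whose density is proportional to the
integrand, and let $Y$ denote a sample from it. When $f$ is an independent Brownian motion,
the law of $(q(x),\pi_x)$ depends neither on $x$ nor on $\varepsilon$, and
\begin{equation}\label{e:Ytail}
\|\pi_x(Y>y)\|_p\le Ce^{-cy/p},\qquad p\ge1 .
\end{equation}
For $p=1$, this holds because the integral over $(y,\infty)$ has an exponentially small
moment of order $1/2$, while the integral over $(0,1)$ has all negative moments. The
general case follows since $\pi_x(Y>y)\le1$. Still for Brownian $f$, set
\[
\bar q=\E[q(0)],\qquad v=\E[\pi_0(Y)],\qquad
c_\star=\tfrac12\E[\operatorname{Var}_{\pi_0}(Y)]>0 .
\]
Given a time step $\tau\in\{1,8^{-1},8^{-2},\dots\}$, define $\varepsilon$ and the map
$\cP_k$ by
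\begin{equation}\label{e:step}
c_\star\varepsilon^{3/2}=G\tau,\qquad
\cP_kf(x-\varepsilon v)=f(x)+\sqrt\varepsilon\,\big(q(x)-\bar q\big).
\end{equation}
The scheme applies $\cP_k$ at time $k\tau$, and then runs $\partial_th=\Lambda h+\eta$ on
$(k\tau,(k+1)\tau]$. Multiples of $\tau$ are called grid times, and $h_{k\tau}$ is the
height before $\cP_k$ is applied. For grid times $s<t$, the resulting map is denoted by
$\Theta^\tau_{s,t}$. It depends only on the \emph{noise of the slab} $[s,t]$, that is, on
$W$ in this interval and on the $B_k$ with $s\le k\tau<t$. We record three properties.

\smallskip
\emph{Stationarity.} If $f$ has Brownian increments and is independent of $B_k$, then
$f+\sqrt\varepsilon q$ has Brownian increments. This is the Burke theorem for the
generalised Brownian queue \cite{OY}. The linear equation also preserves this law. Hence,
if $h_0=B$ is an independent Brownian motion, $u_t=\partial_xh_t$ is a white noise for all
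$t$. We call this the stationary scheme.

\smallskip
\emph{Scaling.} Let $r$ be a power of $4$ with $r^{3/2}\ge\tau$, and let $z\in\R$. Then
$r^{-1/2}h(r^{3/2}t,z+rx)$ is again the scheme, with the same $G$ and with step
$\tau r^{-3/2}$. We call this working \emph{in units $(r,z)$}.

\smallskip
\emph{Convexity.} The map $f\mapsto\Theta^\tau_{s,t}f(y)$ is nondecreasing and convex, and
commutes with constants, because each step has these properties. Its derivative at $f$ in a
bounded direction $\psi$ is $\Ep^f_y[\psi(X_s)]$. Here $X$ is the \emph{polymer}, a Markov
chain that runs backwards in time from $X_t=y$. In each step it first moves as the stable
process for a time $\tau$, reaching some point $x$, and then moves to
$x+\varepsilon v-\varepsilon Y$ with $Y\sim\pi_{x+\varepsilon v}$. The symbol $\Ep$ always
denotes the average over the polymer with the environment fixed. By Jensen's inequality in
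each step,
\begin{equation}\label{e:tangent}
\Ep_y^f[\psi(X_s)]\le\Theta^\tau_{s,t}(f+\psi)(y)-\Theta^\tau_{s,t}f(y)
\end{equation}
for all continuous $\psi=O(\jb x^{3/4})$ that are bounded below.

\smallskip
For a probability measure $\rho$ on $\R$, its \emph{overlap} at scale $r$ is
\[
\cO_r(\rho)=\sum_{z\in r\Z}\rho\big([z,z+r)\big)^2 .
\]
The following estimate is the core of the paper.

\begin{prop}\label{p:overlap}
There are $G_\star>0$ and $C$ such that the following holds for $G\le G_\star$ and all
$\tau$. In the stationary scheme, let $\rho_t$ be the law at the grid time $t$ of the
polymer started from a given point at the grid time $t_0>t$. Then, for every dyadic
$r\ge\tau^{2/3}$,
\[
\E\big[\cO_r(\rho_t)\big]\le C\,r^{3/5}(t_0-t)^{-2/5}.
\]
\end{prop}

Until Section \ref{s:limit}, all constants are uniform in $\tau$ and in $G\le1$.

\section{The nonlinear term in equilibrium}\label{s:nonlin}

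In this section we consider the stationary scheme. We put
$\mathcal B_k(\varphi)=(\cP_kh_{k\tau}-h_{k\tau})(\varphi)$, for smooth test functions
$\varphi=O(\jb x^{-5/2})$ in $H^1$.

\begin{lem}\label{l:nonlin}
Let $I$ be a half-open interval with grid endpoints and length $|I|\le8$. For $p\ge2$ and
$0<\delta'<\delta$,
\begin{align}
\Big\|\sum_{k\tau\in I}\mathcal B_k(\varphi_k)\Big\|_p
&\le Cp^CG^{1/6}|I|^{1/2}\max_k\|\varphi_k\|_{H^1},\label{e:small}\\
\Big\|\int_I(Q_s^\delta-Q_s^{\delta'})(\varphi)\,\dd s\Big\|_2
&\le C\delta^{1/4}|I|^{1/2}\|\varphi\|_{L^2},\label{e:EE}\\
\Big\|\sum_{k\tau\in I}\mathcal B_k(\varphi)-G\int_IQ_s^\delta(\varphi)\,\dd s\Big\|_2
&\le C\big(\delta^{1/4}+\tau^{1/6}+\tau\delta^{-1/2}\big)\|\varphi\|_{H^1}.\label{e:BG}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: one step of the scheme.} Let $D$ be the Malliavin derivative with respect to
$u=u_{k\tau}$. For $y_1,\dots,y_m<x$, the derivative $D^m_{y_1,\dots,y_m}q(x)$ equals
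$(-\varepsilon^{-1/2})^m$ times the joint cumulant under $\pi_x$ of the indicators
$\1\{\varepsilon Y>x-y_i\}$. It vanishes if some $y_i>x$. By \eqref{e:Ytail}, for $m\le3$,
\begin{equation}\label{e:Dq}
\|D^m_{y_1,\dots,y_m}q(x)\|_p
\le C\varepsilon^{-m/2}\exp\Big\{-\frac{c}{p\varepsilon}\max_i|x-y_i|\Big\}.
\end{equation}
The same holds for derivatives with respect to $\partial_xB_k$. With
$\tilde\varphi=\varphi(\cdot-\varepsilon v)$, we have
\[
\mathcal B_k(\varphi)=h_{k\tau}(\tilde\varphi-\varphi)
+\sqrt\varepsilon\int\tilde\varphi(x)\,(q(x)-\bar q)\,\dd x .
\]
The projection of this variable on the first chaos of $u$ is $u(\ell)$, where
\[
\ell(y)=\int_{y-\varepsilon v}^y\varphi(x)\,\dd x
-\int_y^\infty\tilde\varphi(x)\,\E[\pi_x(\varepsilon Y>x-y)]\,\dd x .
\]
Both terms are convolutions of $\varphi$ with kernels of mass $\varepsilon v$ and width of
order $\varepsilon$. Hence $\|\ell\|_{L^2}\le C\varepsilon^2\|\varphi'\|_{L^2}$. By the
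triangle inequality, these projections contribute at most
$C\sqrt{p\varepsilon}\,|I|\max_k\|\varphi_k\|_{H^1}$ to \eqref{e:small}.

Let $Z_k=\mathcal B_k(\varphi_k)-u(\ell_k)$ and $V_k=\E[Z_k\,|\,u]$. By \eqref{e:Dq} and
\eqref{e:pisier}, $\|Z_k\|_p\le Cp^C\varepsilon\|\varphi_k\|_{L^2}$. The function $V_k$ has
no component in the chaoses of order $0$ and $1$. Since $D^2q\ge0$ has integral
$\varepsilon\operatorname{Var}_{\pi_x}(Y)$, its component in the second chaos is
\[
c_\star\varepsilon^{3/2}Q^{\kappa}(\varphi_k)=G\tau Q^{\kappa}(\varphi_k),
\]
for a probability density $\kappa$ whose first absolute moment is $O(\varepsilon)$.

\emph{Step 2: reduction to a time integral.} Let $\widetilde P_t$ be the Markov semigroup of
the slope under the linear equation. For every $k$ except the first one, consider
\[
Z_k-\frac1\tau\int_{(k-1)\tau}^{k\tau}\widetilde P_{k\tau-s}V_k(u_s)\,\dd s .
\]
This variable is centred given the history up to and including $\cP_{k-1}$, and it is
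determined by the history up to and including $\cP_k$. By Burkholder's inequality, the sum
of these variables, together with the first $Z_k$, has $L^p$ norm at most
\[
Cp^C\varepsilon(|I|/\tau)^{1/2}\max_k\|\varphi_k\|_{L^2}
\le Cp^C\varepsilon^{1/4}|I|^{1/2}\max_k\|\varphi_k\|_{L^2}.
\]
Note that $\varepsilon^{1/4}\le C(G\tau)^{1/6}$. It remains to estimate the time integral of
$F_s(u_s)$, where $F_s=\tau^{-1}\widetilde P_{k\tau-s}V_k$ for $(k-1)\tau<s\le k\tau$.

\emph{Step 3: smoothing.} Let $P_t$ be the symmetric semigroup of Lemma \ref{l:ito}. The
operator $P_t\widetilde P_{k\tau-s}$ is the second quantisation of the convolution with a
probability density $K$ such that $\|K\|_{L^2}^2\le Ct^{-2/3}$. For all $a_1,\dots,a_m$,
\begin{equation}\label{e:tensor}
\Big\|\int|\varphi(x)|\prod_{i=1}^mK(y_i-x-a_i)\,\dd x\Big\|_{L^2(\R^m)}
\le\|K\|_{L^2}^{m-1}\|\varphi\|_{L^2}.
\end{equation}
To see this, expand the square. The autocorrelation of $K$ appears to the power $m$; it has
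integral one and is bounded by $\|K\|_{L^2}^2$.

The variable $DP_tF_s$ is centred. We bound it by \eqref{e:pisier}, and then use
Minkowski's inequality, \eqref{e:Dq} and \eqref{e:tensor} with $m=2$. This gives
\[
\|DP_tF_s\|_p\le Cp^C\tau^{-1}\varepsilon^{3/2}t^{-1/3}\|\varphi_k\|_{L^2}
\le Cp^CG\,t^{-1/3}\|\varphi_k\|_{L^2}.
\]
Since $t^{-5/6}$ is integrable at zero, Lemma \ref{l:ito} proves \eqref{e:small}.

For the part of $F_s$ in the chaoses of order at least $3$, we may apply \eqref{e:pisier}
twice and take $m=3$. The last bound then holds with the extra factor
$\min(1,\varepsilon^{1/2}t^{-1/3})$. By Lemma \ref{l:ito}, this part contributes
$O(\varepsilon^{1/4}\|\varphi\|_{L^2})$ to \eqref{e:BG}.

Finally, suppose that two densities $\kappa,\kappa'$ have first absolute moments
$O(\delta)$. Then $|\hat\kappa-\hat\kappa'|\le C\min(1,\delta|k|)$, and Plancherel's
identity gives
\[
\|DP_t(Q^\kappa-Q^{\kappa'})(\varphi)\|_2
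\le Ct^{-1/3}\min(1,\delta t^{-2/3})\|\varphi\|_{L^2}.
\]
Lemma \ref{l:ito} now yields \eqref{e:EE}. The second chaos of $F_s$ is
$GQ^{\kappa_s}(\varphi)$, where $\kappa_s$ has first absolute moment $O(\tau^{2/3})$, so the
same bound yields \eqref{e:BG}. The term $\tau\delta^{-1/2}$ accounts for the last linear
phase in $I$.
\end{proof}

For a grid time $s$, Duhamel's formula reads
\begin{equation}\label{e:duhamel}
h_s(\varphi)=h^{\rm lin}_s(\varphi)
+\sum_{k\tau<s}\mathcal B_k\big(e^{(s-k\tau)\Lambda^*}\varphi\big),
\end{equation}
where $h^{\rm lin}$ solves the linear equation with the same initial condition and the same
$W$. Fix a smooth probability density $\phi$ supported in $[-1/8,1/8]$, and let
$\phi_R=R^{-1}\phi(\cdot/R)$. For $s\le8$ and $R\ge1$, the variable
$(h_s^{\rm lin}-h_0)(\phi_R)$ is a centred Gaussian with variance at most
\[
C\||\partial|^{1/2}\phi_R\|_{L^2}^2+C\||\partial|^{-1/4}\phi_R\|_{L^2}^2\le CR^{-1/2}.
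\]
Combining this with \eqref{e:small}, we obtain for $s\le8$ and $R\ge1$
\begin{equation}\label{e:stat}
\|(h_s-h_0)(\phi_R)\|_p\le Cp^CR^{-1/4},\qquad
\big\|\,\|h_s\|_{C^{1/4}[-1,1]}\big\|_p\le Cp^C .
\end{equation}
The second bound follows from the first with $R=1$, since $h_s$ has Brownian increments.

\section{Deterministic initial conditions}\label{s:det}

In this section $\Theta=\Theta^\tau_{0,s}$ for a grid time $s\le8$, and $B$ is an auxiliary
Brownian motion, independent of the noise.

\begin{lem}\label{l:barrier}
For $A\ge1$ and $p\ge2$,
\[
\Big\|\sup_{|x|\le1}|\Theta(\pm A\omega)(x)|\Big\|_p\le C(pA)^C .
\]
\end{lem}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For
$j\ge2$ and a large constant $C_1$, set
\[
R=2^j,\qquad \psi_j=C_1Aj^4R^{1/2}\chi(\cdot/R),\qquad
\Delta_j=\Theta(B+\psi_j)-\Theta B\ge0 .
\]
Since $\|\psi_j'\|_{L^2}\le CAj^4$, the bounds \eqref{e:stat} and \eqref{e:CM} give
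\begin{equation}\label{e:high}
\big\|\,\|\Delta_j\|_{C^{1/4}[-1,1]}\big\|_p\le C(pAj)^C .
\end{equation}

We next show that $\Delta_j$ has a small mean. Let $\tilde\psi=\psi_j(8\,\cdot)$ and
$\tilde\Delta=\Theta(B+\tilde\psi)-\Theta B$. For $|a|\le R/2$ we have
$\psi_j\le\tilde\psi(\cdot-a)$. Monotonicity and translation invariance therefore give
$\E[\Delta_j(x)]\le\E[\tilde\Delta(x')]$ for $|x|\le1$ and $|x'|\le R/8$. We average over
$x'$ with the density $\phi_R$. As $\tilde\psi$ vanishes on the support of $\phi_R$,
\[
\tilde\Delta(\phi_R)=\big(\Theta(B+\tilde\psi)-(B+\tilde\psi)\big)(\phi_R)
-(\Theta B-B)(\phi_R).
\]
By \eqref{e:stat} and \eqref{e:CM}, it follows that $\E[\Delta_j(x)]\le C2^{-j/4}(Aj)^C$ for
$|x|\le1$.

On $[-1,1]$ we have
$\sup\Delta_j\le C\|\Delta_j\|_{L^1}^{1/5}\|\Delta_j\|_{C^{1/4}}^{4/5}$, so that
$\E[\sup\Delta_j]\le C2^{-j/20}(Aj)^C$. Interpolating with \eqref{e:high} in $L^{2p}$, we get
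\begin{equation}\label{e:sumD}
\sum_{j\ge2}\Big\|\sup_{[-1,1]}\Delta_j\Big\|_p
\le C\sum_{j\ge2}2^{-j/(40p)}(pAj)^C\le C(pA)^{C}.
\end{equation}

Choose $K$ such that the event $\{|B|\le K\omega\}$ has probability at least $1/2$. If $C_1$
is large enough, then $A\omega\le B+CA+\sum_{j\ge2}j^{-2}\psi_j$ on this event. Since
$\sum_{j\ge2}j^{-2}<1$, monotonicity, convexity and monotone convergence give
\[
\Theta(A\omega)\le CA+\Theta B+\sum_{j\ge2}j^{-2}\Delta_j .
\]
On the same event, convexity also gives
\[
\Theta(-A\omega)\ge2\Theta B-\Theta(2B+A\omega)\ge2\Theta B-\Theta\big((A+2K)\omega\big).
\]
The functions $\Theta(-A\omega)\le\Theta(A\omega)$ are independent of $B$. The claim thus
follows from \eqref{e:stat} and \eqref{e:sumD}.
\end{proof}

\begin{cor}\label{c:Xi}
There is $C_0\ge1$ with the following property. For every $\delta\in(0,1)$ there is a
variable $\Xi\ge1$, depending only on the noise of the slab and satisfying
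$\|\Xi\|_p\le C_\delta p^{C}$, such that for all $f$, all $y\in\R$ and all $A\ge1$,
\begin{equation}\label{e:Xi}
|f-f(y)|\le A\,\omega(\cdot-y)
\quad\Longrightarrow\quad
|\Theta f(y)-f(y)|\le A^{C_0}\jb y^\delta\,\Xi .
\end{equation}
Moreover, if $[f]_\delta,[g]_\delta\le A$, then
\begin{equation}\label{e:lip}
|(\Theta f-f)(y)-(\Theta g-g)(y)|
\le CA^{C_0}\jb y^{(C_0+1)\delta}\,\Xi\,[f-g]_\delta .
\end{equation}
\end{cor}

\begin{proof}
Let $C_0$ exceed the exponent in Lemma \ref{l:barrier} by one, and put
\[
\Xi=1+C\sup_{y\in\Z}\ \sup_{A\in\{1,2,4,\dots\}}A^{-C_0}\jb y^{-\delta}
\max_\pm\sup_{|x-y|\le1}\big|\Theta(\pm A\omega(\cdot-y))(x)\big| .
\]
Summing $p$-th powers, for $p>2/\delta$, proves the moment bound. Then \eqref{e:Xi} follows
by comparison, since a shift of at most one changes $\omega$ by a bounded factor. If
$d=[f-g]_\delta\in(0,1]$, convexity gives
\[
\Theta g-\Theta f\le d\,\big[\Theta\big(f+(g-f)/d\big)-\Theta f\big].
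\]
Applying \eqref{e:Xi} to the two terms on the right, and then exchanging $f$ and $g$, proves
\eqref{e:lip}. For $d>1$, \eqref{e:lip} follows directly from \eqref{e:Xi}.
\end{proof}

The next lemma is the only place where $G$ has to be small.

\begin{lem}\label{l:linear}
Let $K,R\ge1$ and $\sigma>0$, and let $\psi$ be bounded and Lipschitz, with $\psi'\in L^2$.
There is $G_1>0$ such that the following holds for $G\le G_1$, all $\tau$ and all grid times
$s\le8$. There is an event of probability at least $1-\sigma$, depending only on the noise of
the slab $[0,s]$, on which
\[
\Ep_y^g[\psi(X_0)]\le e^{s\Lambda}\psi(y)+\sigma
\]
for all $|y|\le R$ and all $g$ such that $|g-g(0)|\le K\omega$.
\end{lem}

\begin{proof}
We may assume that $\psi(0)=0$. By \eqref{e:tangent} and monotonicity, for every $A>0$,
\[
\Ep_y^g[\psi(X_0)]\le A^{-1}\big[\Theta(K\omega+A\psi)-\Theta(-K\omega)\big](y).
\]
The right-hand side depends only on the noise. We use it to define the event, and bound it
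with the help of
\[
\Theta(K\omega+A\psi)\le\tfrac12\Theta(2K\omega-B)+\tfrac12\Theta(B+2A\psi).
\]
Let $h^{\rm lin}$ be the linear solution started from $B$. By Corollary \ref{c:Xi} and
Gaussian bounds, there is $M$, independent of $A$, $G$, $\tau$ and $s$, such that with
probability at least $1-\sigma/3$ the functions $\Theta(2K\omega-B)$, $\Theta(-K\omega)$ and
$h_s^{\rm lin}$ are bounded by $M$ on $[-R-2,R+2]$. Fix $A\ge(2M+2)/\sigma$.

Let $\tilde h=\Theta(B+2A\psi)$. The law of the scheme started from $B+2A\psi$ has a density
with respect to the stationary one, whose $L^2$ norm depends only on $A\psi$. We can
therefore choose $\delta\in(0,1)$ such that, with probability at least $1-\sigma/3$, both
$\tilde h$ and $2Ae^{s\Lambda}\psi$ oscillate by at most one on all subintervals of
$[-R-2,R+2]$ of length $2\delta$.

Apply \eqref{e:duhamel} to the finitely many translates of $\phi_\delta$ centred in
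$\delta\Z\cap[-R-1,R+1]$. By \eqref{e:small} and the same density bound, if $G$ is small
enough, all the sums in \eqref{e:duhamel} are at most one with probability at least
$1-\sigma/3$. On the intersection of the three events,
$\tilde h\le2Ae^{s\Lambda}\psi+M+3$ on $[-R,R]$. This gives the claim.
\end{proof}

\section{Proof of Proposition \ref{p:overlap}}\label{s:overlap}

Let $L\ge64$ be a power of $4$, to be fixed at the end. \emph{Until then, no constant
depends on $L$.} Put $r_j=L^{-j}$. Consider $J\ge0$ with $r_J^{3/2}\ge\tau$, and grid times
\[
t=t_{J+1}<t_J<\dots<t_0,\qquad t_j-t_{j+1}\le8r_j^{3/2}.
\]
The slab $[t_{j+1},t_j]$ will be studied at scale $r_j$.

\subsection{Control of the environment along the scales}

\begin{lem}\label{l:env}
In the stationary scheme, there are variables $\Psi_j(z)\ge1$, for $0\le j\le J$ and
$z\in\R$, with the following properties. In units $(r_j,z)$, the height $g$ at time
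$t_{j+1}$, and the polymer across the $j$-th slab with endpoint $X$, satisfy
\begin{equation}\label{e:env}
|g-g(0)|\le\Psi_j(z)\,\omega,\qquad
\Ep_y^g\big[\jb{X-y}^{1/2}\big]\le\Psi_j(z)\jb y^{1/10}\quad\text{for all }y .
\end{equation}
Moreover, for every $p\ge1$ and all deterministic points $z_0,\dots,z_J$,
\begin{equation}\label{e:LD}
\E\Big[\prod_{j=0}^J\Psi_j(z_j)^p\Big]\le C_p^{J+1}.
\end{equation}
\end{lem}

\begin{proof}
Let $\delta_1=1/(10(C_0+1))$ and $\delta_0=\delta_1/(2(C_0+1))$. Fix $z$ and work in units
$(r_j,z)$. Let $\Xi_j$ be the variable of Corollary \ref{c:Xi} for the $j$-th slab, with
$\delta=\delta_0$. Let $f$ be the height at time $t$, and $N_j=1+[f-f(0)]_{\delta_0}$. Define
\[
D_J=0,\qquad D_{j-1}=L^{-1/2}\Big(D_j+\big((2N_j)^{C_0}\Xi_j\big)^2\Big).
\]
We claim that, in units $(r_j,z)$,
\begin{equation}\label{e:close}
|g-f|\le D_j+\jb\cdot^{\delta_1}.
\end{equation}
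This is clear for $j=J$. Assume that it holds for $j$. The functions
$f\pm\jb\cdot^{\delta_1}$ satisfy the hypothesis of \eqref{e:Xi} at $y$, with
$A=2N_j\jb y^{\delta_0}$. The constant $D_j$ commutes with the map $\Theta$ of the $j$-th
slab. Hence, by comparison,
\[
|\Theta g-f|(y)\le D_j+\jb y^{\delta_1}+(2N_j)^{C_0}\Xi_j\jb y^{\delta_1/2}
\le D_j+\big((2N_j)^{C_0}\Xi_j\big)^2+2\jb y^{\delta_1}.
\]
Passing to units $(r_{j-1},z)$ divides heights by $L^{1/2}$ and distances by $L$. Since
$2L^{\delta_1-1/2}\le1$, this proves \eqref{e:close} for $j-1$.

By \eqref{e:close}, we have $|g-g(y)|\le C(N_j+D_j)\jb y^{\delta_1}\omega(\cdot-y)$. We use
\eqref{e:tangent} with $\psi=\omega(\cdot-y)$, and apply \eqref{e:Xi} to $g$ and to
$g+\psi$. This gives \eqref{e:env} with
\[
\Psi_j(z)=C\,\Xi_j\,(N_j+D_j)^{C_0}.
\]

It remains to prove \eqref{e:LD}. By the moment bound on $\Xi_j$, there is $a\in(0,1)$ such
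that $\Xi_j^a$ has exponential moments of all orders, uniformly. We solve the recursion for
$D_j$, using $L^{-1/2}\le1/2$. We then bound the logarithm by a small power, which is
subadditive. This gives $\theta\in(0,1)$ such that
\[
\log\Psi_j(z)\le C\sum_{k=j}^J\theta^{k-j}\big(\Xi_k(z)^a+N_k(z)\big).
\]
By Lemma \ref{l:haar}, applied to the Brownian motion $h_t-h_t(0)$,
\[
N_k(z)\le1+C\sum_{\ell\in\Z}\jb{\ell-\log_2r_k}^{-3/2}\zeta_\ell(z).
\]
Thus $\sum_j\log\Psi_j(z_j)$ is at most $C(J+1)$ plus a linear combination of the variables
$\Xi_k(z_j)^a$ and $\zeta_\ell(z_j)$, with nonnegative deterministic coefficients.

Group these variables according to the slab $k$ or the level $\ell$. Different groups are
independent. The sum $w$ of the coefficients in a group is at most a constant $\bar w$, and
the sum of all coefficients is at most $C(J+1)$. By Jensen's inequality, the exponential of
$p$ times the sum over a group has expectation at most $M_p^{w/\bar w}$, where $M_p$ bounds
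the exponential moments of order $p\bar w$ of the individual variables. Taking the product
over the groups proves \eqref{e:LD}.
\end{proof}

\subsection{The overlap}
By scaling and translation, we may assume that $1\le t_0-t<8$ and that the polymer starts
from $0$. Take $t_j=t+r_j^{3/2}$ for $1\le j\le J$. In its own units, each slab has a duration
in $[1/2,8]$. We now write $X_j$ for the position of the polymer at time $t_j$, and set
\[
R_j=\Big\langle\frac{X_{j+1}-X_j}{r_j}\Big\rangle,\qquad
\mathcal R=\prod_{j=0}^JR_j^{2/5}.
\]
The moment of order $1/2$ in \eqref{e:env} is not enough to bound the largest mass of a cell
by a power of $r$ greater than $1/2$. In the overlap, however, a long displacement can be paid
for twice. Let $I_z=[z,z+r_{J+1})$ for $z\in r_{J+1}\Z$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
\cO_{r_{J+1}}(\rho_t)
\le\sum_z\Ep\big[\mathcal R\1_{I_z}(X_{J+1})\big]\,
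\Ep\big[\mathcal R^{-1}\1_{I_z}(X_{J+1})\big]
\le\Ep[\mathcal R]\;\mathcal M,
\end{equation}
where $\mathcal M=\sup_z\Ep[\mathcal R^{-1}\1_{I_z}(X_{J+1})]$. We estimate both factors in
$L^p$ with $p=40$.

\smallskip
\emph{The first factor.} Let $z_j$ be the point of $r_j\Z$ closest to $X_j$. By
\eqref{e:env} and the Markov property of the polymer,
\[
\Ep\Big[\prod_{j=0}^J\frac{R_j^{1/2}}{2\Psi_j(z_j)}\Big]\le1 .
\]
Since $R_j^{2/5}=R_j^{1/2}R_j^{-1/10}$, it follows that
\[
\Ep[\mathcal R]\le\sup_{(z_j)}\ \prod_{j=0}^JC\,\Psi_j(z_j)
\Big\langle\frac{z_{j+1}-z_j}{r_j}\Big\rangle^{-1/10},
\]
where the supremum runs over all sequences with $z_0=0$ and $z_j\in r_j\Z$. We bound the
$p$-th power of the supremum by the sum of the $p$-th powers, and use \eqref{e:LD}. The sum
over each $z_{j+1}$ costs a factor $CL$. Hence
\begin{equation}\label{e:first}
\|\Ep[\mathcal R]\|_p\le\big(CL^{1/p}\big)^{J+1}.
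\end{equation}

\emph{The second factor.} Let $\alpha=7/10$. Fix $z$ and put
$w_j(x)=\jb{(x-z)/r_j}^{-\alpha}$. Let $F_j(z)$ be the smallest number such that, for all $y$,
\[
\Ep\big[w_{j+1}(X_{j+1})R_j^{-2/5}\,\big|\,X_j=y\big]\le F_j(z)\,w_j(y).
\]
In units $(r_j,z)$, the function $w_j$ is $\jb\cdot^{-\alpha}$ and $w_{j+1}$ is
$\psi=\jb{L\,\cdot}^{-\alpha}$. Let $|y|\ge1$. If $|X_{j+1}|\ge|y|/2$, then
$\psi(X_{j+1})\le CL^{-\alpha}|y|^{-\alpha}$. Otherwise $R_j\ge|y|/2$, and so
$R_j^{-2/5}\le C|y|^{-9/10}R_j^{1/2}$. By \eqref{e:env}, the conditional expectation is at
most
\begin{equation}\label{e:far}
C\big(L^{-\alpha}+\Psi_j(z)|y|^{-1/10}\big)\jb y^{-\alpha}.
\end{equation}
For $|y|\le1$ it is at most one. Thus $F_j(z)\le C\Psi_j(z)$ always holds.

We apply Lemma \ref{l:linear} to this $\psi$, with
\[
K=L,\qquad R=L^{17},\qquad \sigma=L^{-2p}.
\]
Let $G_\star=\min(G_1,1)$, which depends only on $L$. Call the resulting event
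$\mathcal G_j(z)$, and suppose that it occurs and that $\Psi_j(z)\le L$. For $|y|\ge R$, the
expression \eqref{e:far} is at most $CL^{-\alpha}\jb y^{-\alpha}$. For $|y|\le R$, the lemma
bounds the conditional expectation by
\[
CL^{-\alpha}\int\jb{x-y}^{-5/2}|x|^{-\alpha}\,\dd x+\sigma\le CL^{-\alpha}\jb y^{-\alpha}.
\]
So $F_j(z)\le CL^{-\alpha}$ in this case. Together with the crude bound, this shows that in
all cases
\[
F_j(z)\le CL^{-\alpha}\,\Psi_j(z)^2\big(1+L\1_{\mathcal G_j(z)^c}\big).
\]
The events $\mathcal G_0(z),\dots,\mathcal G_J(z)$ are independent, and each fails with
probability at most $L^{-2p}$. By the Cauchy--Schwarz inequality and \eqref{e:LD},
$\|\prod_jF_j(z)\|_p\le(CL^{-\alpha})^{J+1}$.

Since $w_{J+1}\ge1/2$ on $I_z$, the Markov property gives
\[
\Ep\big[\mathcal R^{-1}\1_{I_z}(X_{J+1})\big]\le2\jb z^{-\alpha}\prod_{j=0}^JF_j(z).
\]
Summing the $p$-th powers over $z\in r_{J+1}\Z$, we obtain
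\begin{equation}\label{e:second}
\|\mathcal M\|_p\le\big(CL^{1/p-\alpha}\big)^{J+1}.
\end{equation}

\emph{Conclusion.} By \eqref{e:CS}, \eqref{e:first} and \eqref{e:second},
\[
\E[\cO_{r_{J+1}}(\rho_t)]\le\big(CL^{-13/20}\big)^{J+1}.
\]
We now fix $L$ so large that $CL^{-13/20}\le L^{-3/5}$. This also fixes $G_\star$. The bound
$r_{J+1}^{3/5}$ then holds for all $J$ with $r_J\ge\tau^{2/3}$. The overlap is at most one and
is nondecreasing along dyadic scales, so Proposition \ref{p:overlap} follows. \qed

\section{Characterization of the limit points}\label{s:limit}

Let $G\le G_\star$. We construct the stationary schemes $h^\tau$ on one probability space,
all from the same $B$ and the same $W$.

\subsection{Compactness in $L^2$}

\begin{prop}\label{p:compact}
Let $t_0\in(0,1]$ be dyadic and $y\in\R$. Every sequence $\tau\to0$ has a subsequence along
which $H^\tau=h^\tau_{t_0}(y)$ converges in $L^2(\PP)$. The limit is measurable with respect
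to $B$ and the restriction of $W$ to $[0,t_0]\times\R$.
\end{prop}

\begin{proof}
The variables $H^\tau$ are bounded in every $L^p$, by \eqref{e:stat}. Since the scheme is a
contraction for the uniform distance, $H^\tau$ is Lipschitz in any direction of the noise that
produces a bounded perturbation of the height. Such directions are dense, and the derivatives
are given by the polymer.

For $k\tau<s\le(k+1)\tau$, let $\rho_s=e^{((k+1)\tau-s)\Lambda^*}\rho_{(k+1)\tau}$. Let
$\varrho_k$ be the density of $e^{\tau\Lambda^*}\rho_{(k+1)\tau}$, translated by
$\varepsilon v$. The derivatives of $H^\tau$ with respect to $W$ and to $\partial_xB_k$ are
\[
D^WH^\tau(s,\cdot)=\sqrt2|\partial|^{-1/4}\rho_s,\qquad
a_k(x')=\int_{x'}^\infty\varrho_k(x)\,\pi_x(\varepsilon Y>x-x')\,\dd x .
\]
If $\Pi$ is an orthogonal projection of finite rank in $L^2([0,t_0]\times\R)$, the Gaussian
Poincar\'e inequality gives
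\begin{equation}\label{e:poinc}
\big\|H^\tau-\E[H^\tau|B,\Pi W]\big\|_2^2
\le\|(1-\Pi)D^WH^\tau\|_2^2+\sum_k\|a_k\|_2^2 .
\end{equation}
We show that, for a suitable $\Pi$, the upper limit of the right-hand side as $\tau\to0$ is
arbitrarily small.

We need two preliminary bounds. The first is the elementary inequality
\begin{equation}\label{e:fourier}
\int_{|k|\le2/r}|\hat\rho(k)|^2\,\dd k\le Cr^{-1}\cO_r(\rho),
\end{equation}
which follows on bounding the indicator of the interval by a Gaussian. The second comes from
Lemma \ref{l:env} with $J=0$, applied at scale $1$ and at a scale $r\in[\tau^{2/3},1]$ that is
a power of $4$. For grid times $s<s'\le t_0$ with $s'-s\le8r^{3/2}$, and for $M\ge1$,
\begin{equation}\label{e:tight}
\E\Ep\big[\jb{X_s}^{1/2}\big]\le C,\qquad
\E\Ep\big[\1\{|X_s-X_{s'}|>\sqrt r,\ |X_{s'}|\le M\}\big]\le Cr^{1/4}(M/r)^{1/10}.
\end{equation}

\emph{The auxiliary Brownian motions.} Let $m=\tau^{-1/100}$, and split $a_k$ according to
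whether $Y\le m$ or $Y>m$. By Young's inequality, the first part has $L^2(\R)$ norm at most
$\varepsilon m\|\varrho_k\|_{L^2}$. By \eqref{e:fourier} and the monotonicity of the overlap,
$\|\varrho_k\|_{L^2}^2\le C\tau^{-2/3}\cO_{\tau^{2/3}}(\rho_{(k+1)\tau})$. By
Proposition \ref{p:overlap}, and the trivial bound $\cO\le1$ in the last step, these parts
contribute to \eqref{e:poinc} at most
\[
C\tau^{-1}\cdot\tau^{4/3}m^2\cdot\tau^{-2/3}\cdot\tau^{2/5}=C\tau^{1/15}m^2\longrightarrow0 .
\]
The second part lies between $0$ and $1$. Its squared norm is thus at most its integral, which
is $\varepsilon\int\varrho_ko$ with $o(x)=\pi_x(Y\1\{Y>m\})$. We have
$\varrho_k\le C\tau^{-2/3}$. By H\"older's inequality, \eqref{e:Ytail} and \eqref{e:tight},
\[
\E\int\varrho_ko\le\Big(\E\int\varrho_k(x)\jb x^{1/2}\dd x\Big)^{4/5}
\Big(C\tau^{-2/3}\int\E[o(x)^5]\jb x^{-2}\dd x\Big)^{1/5}\le C\tau^{-1}e^{-cm}.
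\]
Hence $\sum_k\|a_k\|_2^2\to0$.

\emph{High and low frequencies of $W$.} The squared norm of $D^WH^\tau$ is a multiple of
$\int\!\!\int|k|^{-1/2}|\hat\rho_s(k)|^2\,\dd k\,\dd s$. For dyadic $r\in[\tau^{2/3},1]$, the
bound \eqref{e:fourier} and Proposition \ref{p:overlap} show that the shell
$1/r\le|k|\le2/r$ has an expected contribution at most
\[
Cr^{1/2}\cdot r^{-1}\cdot r^{3/5}=Cr^{1/10}.
\]
For $r<\tau^{2/3}$, we bound $\cO_r$ by $\cO_{\tau^{2/3}}$. Averaging the factor
$\exp\{-2((k+1)\tau-s)r^{-3/2}\}$ over a step gains $r^{3/2}/\tau$, so these shells contribute
$O(\tau^{1/15})$ in total. Thus the frequencies $|k|>K$ contribute at most
$C(K^{-1/10}+\tau^{1/15})$. Since $|\hat\rho_s|\le1$, the frequencies $|k|<1/K$ contribute at
most $CK^{-1/2}$.

\emph{Intermediate frequencies.} By \eqref{e:tight}, the maps
$(s,k)\mapsto\hat\rho_s(k)\in L^2(\PP)$ are asymptotically equicontinuous on
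$[0,t_0]\times[-K,K]$ as $\tau\to0$. Let $\Pi$ project on the functions whose spatial Fourier
transform is supported in $1/K\le|k|\le K$ and is constant on the cells of a symmetric grid in
$(s,k)$. Taking first $K$ large and then the grid fine makes the upper limit of
\eqref{e:poinc} as small as we wish.

\emph{Conclusion.} By \eqref{e:lip}, we can replace $B$ by a function $B'$ of $B$ with finitely
many values in $\cX$, with an $L^2$ error in $H^\tau$ that is small uniformly in $\tau$. After
this replacement, $\E[H^\tau|B,\Pi W]$ is a function of $(B',\Pi W)$. It is bounded in $L^2$.
It is also Lipschitz in the finite-dimensional variable $\Pi W$, uniformly in $\tau$, because
$|\partial|^{-1/4}$ maps the range of $\Pi$ to bounded functions. By the Arzel\`a--Ascoli
theorem, such functions form a relatively compact subset of $L^2(\PP)$. The proposition
follows.
\end{proof}

\subsection{Identification of the limiting equation}

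\begin{proof}[Proof of Theorem \ref{t:strong}]
By a diagonal argument, $h^\tau_t(y)$ converges in $L^2$ along a subsequence, for all dyadic
$t$ and rational $y$. Let $u^\tau=\partial_xh^\tau$. For $H\in\mathcal S(\R)$,
\begin{equation}\label{e:dynkin}
u_t^\tau(H)-u_0(H)-\int_0^tu_s^\tau(\Lambda^*H)\,\dd s+\sum_{k\tau<t}\mathcal B_k(H')
=-\eta(\1_{[0,t]}\otimes H').
\end{equation}
By \eqref{e:small}, $\|u_t^\tau(H)-u_s^\tau(H)\|_p\le C_p(H)(|t-s|+\tau)^{1/2}$, where $C_p$ is a
continuous seminorm on $\mathcal S(\R)$. The spatial increments of $h^\tau_t$ are Brownian.
Hence $u_t^\tau(H)$ converges in $L^2$ for all $t$ and $H$. By Kolmogorov's criterion, the
limit $u$ has a continuous $\mathcal S'(\R)$-valued version. It has white noise marginals and
is adapted to $(B,W)$.

Condition (1) of Definition \ref{d:energy} follows from \eqref{e:EE}, with $\vartheta=1/2$. By
\eqref{e:BG}, the limit of \eqref{e:dynkin} is $M_t(H)=-\eta(\1_{[0,t]}\otimes H')$. This
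proves condition (2), and shows that the noise of $u$ is $W$.

The reversed process $\hat u^\tau_t=u^\tau_{1-t}$ is Markov. Between grid times it solves the
linear equation with $\Lambda^*$ in place of $\Lambda$. Therefore, the process
\[
\hat u^\tau_t(H)-\hat u^\tau_0(H)-\int_0^t\hat u^\tau_s(\Lambda H)\,\dd s
-\sum_{1-t\le k\tau<1}\mathcal B_k(H')
\]
is a Brownian motion with variance $2t\||\partial|^{3/4}H\|_{L^2}^2$, whose increments are
independent of the past of $\hat u^\tau$. These properties pass to the limit and give
condition (3).

We have constructed a stationary energy solution of the form $u=\mathcal F(u_0,W)$, which is
adapted and has noise $W$. Let $\tilde u$ be any other one, with noise $\widetilde W$. By
Proposition \ref{p:law}, the pair $(\tilde u,\widetilde W)$ has the same law as $(u,W)$. This
law is carried by the set $\{u=\mathcal F(u_0,W)\}$. Hence
$\tilde u=\mathcal F(\tilde u_0,\widetilde W)$ almost surely.
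\end{proof}

The same passage to the limit, with a general test function, shows that every limit point of
$h^\tau$ satisfies \eqref{e:height}. It is thus determined by $(B,W)$. Consequently, the whole
family $h^\tau_1$ converges in probability to $h_1$. The convergence is locally uniform, as the
spatial increments are Brownian.

\subsection{Construction of the flow}

\begin{proof}[Proof of Theorem \ref{t:flow}]
By scaling and translation, we construct the map for $[s,t]=[0,1]$. Along a subsequence,
$\Theta^\tau_{0,1}B\to h_1$ locally uniformly, almost surely. By Fubini's theorem and the
description of the support of $B$, there is a countable dense set $\mathcal D\subset\cX$ such
that, almost surely, $\Theta^\tau_{0,1}f$ converges locally uniformly along this subsequence
for all $f\in\mathcal D$, with limits that are measurable with respect to $W$.

Let $\Xi^\tau_\delta$ be the variables of Corollary \ref{c:Xi}. Apply Fatou's lemma to a
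weighted sum of these variables over $\delta\in\{1/2,1/3,\dots\}$. Almost surely, we obtain a
further, random subsequence along which $\Xi^\tau_\delta$ is bounded for each of these
$\delta$. By \eqref{e:lip}, along this subsequence $\Theta^\tau_{0,1}f$ converges locally
uniformly for every $f\in\cX$. Call the limit $\Theta_{0,1}f$.

The limit satisfies \eqref{e:Xi} and \eqref{e:lip}, with finite random constants, for
arbitrarily small $\delta$. It therefore maps $\cX$ continuously into itself. In particular, it
is determined by its values on $\mathcal D$, and so it is measurable with respect to $W$.
Monotonicity, convexity and commutation with constants pass to the limit, and they imply the
contraction property. This proves (2).

By \eqref{e:lip} again, $\Theta^\tau_{0,1}f\to\Theta_{0,1}f$ in probability along the first
subsequence, for each fixed $f$. Integrating over $f$ with respect to the law of $B$ gives (1).

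Two continuous maps that satisfy (1) agree, almost surely, at almost every Brownian path.
Hence they agree on $\cX$, which proves uniqueness. Finally, the restriction of a stationary
energy solution to a subinterval is again one, and its initial condition is independent of the
later noise. By Theorem \ref{t:strong}, the two sides of (3) thus agree at an independent
Brownian motion. By uniqueness, they coincide.
\end{proof}

\appendix

\section{Some useful Gaussian estimates}\label{a:gauss}

Let $D$ be the Malliavin derivative with respect to a white noise. For $F$ with values in a
Hilbert space and $p\ge2$, the inequality of Maurey and Pisier \cite{Pis} gives
\begin{equation}\label{e:pisier}
\|F-\E F\|_p\le C\sqrt p\,\|DF\|_p .
\end{equation}

Let $\psi(0)=0$ and $\kappa=\|\psi'\|_{L^2}$. By the Cameron--Martin theorem, the density of
$B+\psi$ with respect to $B$ has $L^{q'}$ norm $e^{\kappa^2/(2(q-1))}$, where $q'$ is conjugate
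to $q$. H\"older's inequality with $q=2+\kappa^2$ shows that, for any function $F$ of $B$ and of
independent variables,
\begin{equation}\label{e:CM}
\|F(B+\psi)\|_p\le2\,\|F(B)\|_{p(2+\kappa^2)} .
\end{equation}

The next lemma is the forward-backward martingale estimate, or It\^o trick, of \cite{GuJ},
written for the scheme.

\begin{lem}\label{l:ito}
Let $P_t=e^{tS}$ be the second quantisation of $e^{-t|\partial|^{3/2}}$. Let $F_s$ be centred
functions of a white noise, piecewise continuous in $s$ with values in $L^p$. For the
stationary scheme, $p\ge2$ and $|I|\le8$,
\[
\Big\|\int_IF_s(u_s)\,\dd s\Big\|_p\le C\sqrt{p|I|}\,\sup_s\int_0^\infty
e^{-t}\big(1+t^{-1/2}\big)\|DP_{t/2}F_s\|_p\,\dd t .
\]
\end{lem}

\begin{proof}
By approximation, we may assume that $F_s$ is piecewise constant in $s$. Let
$\chi_s=\int_0^\infty e^{-t}P_tF_s\,\dd t$, so that $F_s=\chi_s-S\chi_s$. The integral of
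$\chi_s(u_s)$ is bounded by the triangle inequality and \eqref{e:pisier}.

Between grid times, the generators of $u$ and of its time reversal have sum $2S$. Consider an
interval on which $\chi_s$ is constant and $u$ does not jump. Adding the forward and the
backward It\^o formulae on it cancels the boundary terms. Summing over such intervals,
$-2\int_IS\chi_s(u_s)\,\dd s$ is the sum of a forward and a backward continuous martingale.
Each has quadratic variation $2\int_I\||\partial|^{3/4}D\chi_s(u_s)\|_{L^2}^2\,\dd s$. We
conclude by the Burkholder--Davis--Gundy inequality and the identity
\[
DP_tF=e^{-t|\partial|^{3/2}/2}P_{t/2}DP_{t/2}F ,
\]
since $|\partial|^{3/4}e^{-t|\partial|^{3/2}/2}$ has norm at most $Ct^{-1/2}$ on $L^2(\R)$.
\end{proof}

\begin{lem}\label{l:haar}
Let $B$ be a Brownian motion. There are variables $\zeta_\ell(z)\ge0$, for $\ell\in\Z$ and
$z\in\R$, with uniformly sub-Gaussian tails, such that the families $\zeta_\ell(\cdot)$ are
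independent and the following holds. For dyadic $r$, $\delta>0$ and
$f(x)=r^{-1/2}(B(z+rx)-B(z))$,
\[
[f]_\delta\le C_\delta\sum_{\ell\in\Z}\jb{\ell-\log_2r}^{-3/2}\zeta_\ell(z).
\]
\end{lem}

\begin{proof}
Expand $\partial_xB$ in the Haar basis of $L^2(\R)$. The coefficients $g_I$, indexed by the
dyadic intervals, are independent standard Gaussians. Put
\[
\zeta_\ell(z)=\sup_{|I|=2^\ell}
\frac{|g_I|}{\log^{1/2}\big(2+2^{-\ell}\operatorname{dist}(I,z)\big)} .
\]
A union bound gives the tail estimate. Let $i=\ell-\log_2r$ and $d=|x-y|$. The primitives of
the Haar functions of one level are tents with disjoint supports. Hence this level contributes
to $|f(x)-f(y)|$ at most
\[
C\min\big(2^{i/2},2^{-i/2}d\big)\log^{1/2}\big(2+2^{-i}(|y|+d)\big)\,\zeta_\ell(z).
\]
After division by $\omega(d)\jb y^\delta$, the coefficient of $\zeta_\ell(z)$ is at most
$C_\delta2^{i/2}\jb i^{1/2}$ for $i\le0$, and at most $C_\delta\jb i^{-3/2}$ for $i>0$.
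\end{proof}

\end{document}
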